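\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sL}{\mathcal L}
\newcommand{\ball}{\mathcal B}
\newcommand{\ee}{\mathbf e}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\om}{\omega}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Invariance principles without moments]{Quenched and annealed invariance principles for mixing conductances without moment conditions}
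\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the random walk among positive conductances on $\Z^d$, $d\ge2$, whose law is stationary, symmetric and strongly mixing. No moment condition is imposed. We prove that the weak (annealed) invariance principle holds up to a change of time, whatever the rate of mixing. If the mixing coefficients satisfy $\int^\infty\alpha(r)\,dr/r<\infty$, then the quenched invariance principle holds, with diffusive scaling and a non-degenerate limit. This integral test is sharp.
\end{abstract}

\maketitle

\section{Introduction}

Barlow, Burdzy and Tim\'ar \cite{BBT1,BBT2} found an ergodic environment of conductances in which the random walk satisfies the weak (annealed) invariance principle but not the quenched one. Their conductances are both heavy tailed and strongly dependent. Heavy tails alone are harmless, since for independent positive conductances the quenched principle holds for every distribution. This article determines how fast an environment must mix when nothing is assumed about the tails. The answer differs for the two principles. The weak one, understood up to a change of time, needs no rate of mixing, while the quenched one is governed by an integral test. We first describe the model.

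Fix $d\ge2$. To each nearest neighbour edge $e=\{x,x'\}$ of $\Z^d$ attach a random conductance $\mu_e=\mu_{xx'}\in(0,\infty)$, defined on a space $(\Omega,\sF,\bP)$. We always assume that the environment is \emph{stationary} and \emph{symmetric}: its law is invariant under translations and under permutations and reflections of the coordinates. Given $\om\in\Omega$, let $P^x_\om$ be the law of the variable speed random walk $X$ started at $x$, with generator
\[
\sL f(x)=\sum_{x'\sim x}\mu_{xx'}(f(x')-f(x)).
\]
A priori $X$ may explode, but the sequence of sites it visits is always defined.

Write $|x|$ for the $\ell^\infty$ norm, $\|x\|_2$ for the Euclidean norm, and $\ball(x,r)=\{x'\in\Z^d:|x'-x|\le r\}$. Let $\sF(A)$ be the $\sigma$-field generated by the conductances of edges with both ends in $A$. For $r\ge1$ the mixing coefficient is
\[
\alpha(r)=\sup\big\{|\bP(F\cap G)-\bP(F)\bP(G)| :\ s\ge r,\ F\in\sF(\ball(0,s)),\ G\in\sF(\Z^d\setminus\ball(0,2s))\big\}.
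\]

The distance between two continuous curves $\gamma,\gamma':[0,1]\to\R^d$ is $\inf_\lambda\sup_t|\gamma(t)-\gamma'(\lambda(t))|$, where $\lambda$ runs over increasing homeomorphisms of $[0,1]$. Let $\Gamma^\eps$ be the polygonal curve through the successive positions of $\eps X$, stopped when it reaches the Euclidean unit sphere. Let $W$ be a standard Brownian motion, and $\Gamma$ its path stopped in the same way.

\begin{definition}
(i) The \emph{quenched functional CLT} (QFCLT) holds with limit $\Sigma W$ if, for $\bP$-a.e.\ $\om$, the law of $(\eps X_{t/\eps^2})_{t\ge0}$ under $P^0_\om$ converges to that of $\Sigma W$ in the Skorokhod topology as $\eps\to0$.

(ii) The \emph{weak invariance principle holds up to time change} if $E^0_\om F(\Gamma^\eps)\to EF(\Gamma)$ in $\bP$-probability for every bounded continuous function $F$ on curves. This implies convergence under the annealed law $\bE P^0_\om$.

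(iii) The \emph{quenched invariance principle holds up to time change} if, for $\bP$-a.e.\ $\om$, the law of $\Gamma^\eps$ under $P^0_\om$ converges to that of $\Gamma$.
\end{definition}

For i.i.d.\ conductances the QFCLT was proved in full generality in \cite{ABDH}, following \cite{BP,M,BD}. For ergodic environments the weak principle holds when $\bE\mu_e<\infty$, with a limit that may vanish \cite{DFGW}. The QFCLT was proved in \cite{Bi} when $d=2$ and $\bE(\mu_e+\mu_e^{-1})<\infty$, and in \cite{ADS,BS} in higher dimensions under higher moments. Correlated percolation clusters are treated in \cite{PRS} under strong decoupling inequalities, and in \cite{DNS} with conductances satisfying moment conditions. The result of \cite{BBT2} shows that ergodicity alone is not enough.

\begin{theorem}[\cite{BBT2}]\label{T:old}
For each $0<p<1$ there is a stationary, symmetric, ergodic environment on $\Z^2$, in which $\mu_e^p$ and $\mu_e^{-p}$ are integrable, such that $(\eps X_{t/\eps^2})$ converges in law to $W$ in $\bP$-probability but the QFCLT fails.
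\end{theorem}

We prove the following three theorems.

\begin{theorem}\label{T:weak}
If $\alpha(r)\to0$ as $r\to\infty$, then the weak invariance principle holds up to time change.
\end{theorem}

\begin{theorem}\label{T:quenched}
If
\begin{equation}\label{e:dini}
\int_1^\infty\alpha(r)\,\frac{dr}{r}<\infty,
\end{equation}
then $X$ does not explode, and the QFCLT holds with limit $\sigma W$ for a constant $\sigma\in(0,\infty)$.
\end{theorem}

\begin{theorem}\label{T:sharp}
Let $a:[1,\infty)\to(0,1]$ decrease to $0$, with $\int_1^\infty a(r)\,dr/r=\infty$. There is an environment with $\mu_e\le1$ and $\alpha\le a$ such that\\
(a) the weak invariance principle holds up to time change, but\\
(b) the quenched invariance principle fails, even up to time change, and the QFCLT fails for every invertible $\Sigma$.
\end{theorem}

The hypotheses of Theorems \ref{T:weak} and \ref{T:quenched} are preserved when $\mu_e$ is replaced by any positive function of $\mu_e$. They hold for all finitely dependent environments. If $\mu$ is a finitary factor of an i.i.d.\ field with coding radius $\mathsf R$, a union bound gives $\alpha(r)\le C\,\bE(\mathsf R^d;\mathsf R\ge cr)$. Thus Theorem \ref{T:weak} applies when $\bE\mathsf R^d<\infty$, and Theorem \ref{T:quenched} when $\bE\mathsf R^d\log(1+\mathsf R)<\infty$. We do not treat zero conductances or environments without symmetry. Unlike Theorem \ref{T:old}, Theorem \ref{T:weak} says nothing about the clock of the walk. We expect no general statement about it, because slow mixing allows the origin to lie in infinitely many nested traps of arbitrary depth.

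Theorem \ref{T:weak} is proved by renormalization, without a stationary corrector. At each scale we keep an upper and a lower bound for the conductivity of a typical cube, and call their ratio the contrast. Rare defects, of arbitrary strength, increase the contrast by a constant factor. To offset this we prove a dichotomy: either the lower bound improves greatly at a larger scale, or there are nearly affine functions of small energy, and these improve the upper bound. As a result the contrast is eventually bounded, although the conductivity itself need not be.

Several ingredients come from earlier work. Choosing a scale at which a subadditive energy is almost constant is an idea of Armstrong and Smart \cite{AS}. It was applied to percolation clusters in \cite{AD}. Armstrong and Kuusi \cite{AK} developed it into a renormalization of the ellipticity contrast, and the polynomial bound on the homogenization scale is due to them and Loher \cite{AKL}; see also \cite{ABK} for a superdiffusive model. These are the closest works in method. The papers \cite{AK,AKL} assume coarse-grained ellipticity on large scales, together with quantitative concentration or a finite range of dependence, none of which is available here. We carry the information about smaller scales by a cutoff Sobolev inequality in the sense of Barlow and Bass \cite{BB}, which improves under averaging of cutoff functions as in \cite{AB}. Convergence up to time change is also the form of the invariance principle in \cite{GMS}, where a finite energy hypothesis is made.

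\section{Description of a slowly mixing environment}\label{S:env}

In this section we prove Theorem \ref{T:sharp}, assuming Theorem \ref{T:weak}. Throughout the paper $c$ and $C$ are positive finite constants which may change from line to line. Unless stated otherwise they depend only on $d$.

Let $\lambda_k=c_1a(3^{k+1})$ with $c_1$ small, so that $\sum\lambda_k=\infty$, and let $\eta_k=3^{-dk^2}$. Given $k\ge1$, $x\in\Z^d$ and a lattice unit vector $\ee$, the \emph{cup} $(k,x,\ee)$ consists of the edges leaving $\ball(x,3^k)$, except those leaving it in direction $\ee$. We call $k$ its level. Let each cup of level $k$ be present with probability $\lambda_k3^{-kd}$, independently of the others. For $1\le s\le3^{k+1}$, the expected number of present cups of level $k$ with an edge meeting a given set $\ball(x',s)$ is at most
\begin{equation}\label{e:cups}
C\lambda_k\,s\,3^{-k}.
\end{equation}
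In particular each edge lies in finitely many present cups. Put $\mu_e=\eta_k$ if $k$ is the highest level of such a cup, and $\mu_e=1$ if there is none. This environment is stationary and symmetric.

\begin{proof}[Proof of Theorem \ref{T:sharp}]
(a) A cup with one edge in $\ball(0,s)$ and another outside $\ball(0,2s)$ has $3^{k+1}\ge s$. By \eqref{e:cups}, some such cup is present with probability at most $Cc_1a(s)$. If all such cups are deleted, the conductances in the two regions become independent. Hence $\alpha\le a$ for small $c_1$, and Theorem \ref{T:weak} applies.

(b) Call a cup $(k,x,\ee)$ \emph{central} if $|x|\le3^k/2$. Call it \emph{isolated} if no other present cup of level at least $k$ has an edge meeting $\ball(x,3^k)$. Examine the central cups of level at least $n$ in order of increasing level, and stop at the first one which is present. This happens a.s., since $\sum\lambda_k=\infty$. The unexamined cups remain independent, so by \eqref{e:cups} the cup found is isolated with probability at least $1-C\lambda_n$. As $\lambda_n\to0$, there are a.s.\ infinitely many present, central, isolated cups.

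For one of these let $h(x')$ be the probability that the walk from $x'$ leaves $\ball(x,3^k)$ along an edge of the cup. By the Dirichlet principle the energy of $h$, on the edges meeting $\ball(x,3^k)$, is at most $C3^{k(d-1)}\eta_k$. The straight path from $0$ through the open face has resistance at most $C3^k/\eta_{k-1}$. Therefore
\[
h(0)^2\le C3^{kd}\eta_k/\eta_{k-1}=C3^{-d(k-1)}.
\]
Take $\eps=3^{-k}/(2d)$, along a subsequence on which $\ee$ is constant. Then $\Gamma^\eps$ meets the half-space $\{\xi:\xi\cdot\ee\ge1/(4d)\}$ with $P^0_\om$-probability tending to $1$. The curves with this property form a closed set, and the stopped path of $\Sigma W$ lies outside it with positive probability whenever $\Sigma$ is invertible.
\end{proof}

\section{Preliminary results}

Orient each edge $e=\{x,x'\}$, and write $\nabla f=f(x')-f(x)$ and $\bar f=(f(x)+f(x'))/2$. Then $\nabla(fg)=\bar f\nabla g+\bar g\nabla f$ and $\bar f^2\le\ol{f^2}$, so
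\begin{equation}\label{e:prod}
(\nabla(\chi f))^2\le2\bar\chi^2(\nabla f)^2+2\ol{f^2}(\nabla\chi)^2 .
\end{equation}
Set $\sE_A(f,g)=\sum_{e\subset A}\mu_e\nabla f\,\nabla g$ and $\sE_A(f)=\sE_A(f,f)$, omitting $A$ when $A=\Z^d$. The energy measure of $f$ is
\[
\pi_f(x)=\tfrac12\sum_{x'\sim x}\mu_{xx'}(f(x')-f(x))^2 .
\]
For vector valued functions we add the energies of the components. We write $\nu[g]$ for the integral of $g$ against $\nu$. Thus $\pi_f[g^2]=\sum_e\mu_e\ol{g^2}(\nabla f)^2$.

Let $k\ge1$, $r=3^k$ and $\alpha_k=\alpha(3^k)$. The \emph{cubes of level $k$} are the sets $Q_z=\ball(rz,r/2)$, $z\in\Z^d$. They partition $\Z^d$, and the partitions at different levels are nested. Put $\lambda Q_z=\ball(rz,\lambda r/2)$. A \emph{cutoff} for a cube $Q$ is a function with values in $[0,1]$ which equals $1$ on $Q$ and $0$ outside $2Q$. Let $u_Q$ be the cutoff of least energy, and put $\capa(Q)=\sE(u_Q)$ and $\pi_Q=\pi_{u_Q}$. The measure $\pi_Q$ has mass $\capa(Q)$ and is supported in $3Q$.

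\begin{lemma}\label{L:cacc}
(a) If $\phi$ is a cutoff for $Q$, then $\pi_Q[g^2]\le2\pi_\phi[g^2]+8\sE_{3Q}(g)$ for all $g$.\\
(b) If $\chi$ has finite support, $g\ge0$, and $\sL g\ge0$ on the support of $\chi$, then
$\sum_e\mu_e\ol{\chi^2}(\nabla g)^2\le4\pi_\chi[g^2]$.
\end{lemma}

\begin{proof}
(a) The function $\eta=u_Q-\phi$ satisfies $|\eta|\le1$, and $u_Q$ is harmonic on its support. So $\sE(u_Q,g^2\eta)=0$, which gives
\[
\pi_Q[g^2]=\sum_e\mu_e\nabla u_Q\big(\ol{g^2}\,\nabla\phi-2\bar\eta\bar g\nabla g\big)
\le\pi_Q[g^2]^{1/2}\big(\pi_\phi[g^2]^{1/2}+2\sE_{3Q}(g)^{1/2}\big).
\]
(b) We have $0\ge\sE(g,\chi^2g)=\sum\mu_e\ol{\chi^2}(\nabla g)^2+2\sum\mu_e\bar g\bar\chi\nabla g\nabla\chi$. Now use the Cauchy--Schwarz inequality.
\end{proof}

Fix a level $k$ and write $u_z=u_{Q_z}$, $\pi_z=\pi_{Q_z}$. For a function $g$ of the index $z$ define
\[
Ig=\frac{\sum_zg(z)u_z}{\sum_zu_z},\qquad g^\sharp(z)=\max_{|y-z|\le2}|g(y)-g(z)|.
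\]
Then $Ig(x)$ is a convex combination of the values $g(z)$ with $|x-rz|\le r$. The denominator is at least $1$, and the indices $z$ for which $2Q_z$ meets a given edge are within distance $2$ of each other. Subtracting one of their values $g(z)$ from $g$, we get $|\nabla Ig|\le C\sum_zg^\sharp(z)|\nabla u_z|$ on that edge. Hence
\begin{equation}\label{e:interp}
\pi_{Ig}\le C\sum_zg^\sharp(z)^2\,\pi_z .
\end{equation}

Put $\kappa=1/(100d)$.

\begin{lemma}\label{L:count}
For each cube $Q_z$ of level $k$ let $F_z\in\sF(9Q_z)$ be an event of probability at most $p$. If $L\ge C$ and $p\le L^{-2d}$, then the probability that $F_z$ occurs for more than $\kappa L$ indices with $|z|\le4L$ is at most $p^{cL}+CL^d\alpha_k$.
\end{lemma}

\begin{proof}
Split the indices into $15^d$ classes modulo $15$, each of size at most $L^d$. Let $q_n$ be the probability that at least $n$ events in a given class occur. In that case some $F_z$ occurs together with $n-1$ others in the class, and the others are determined outside $18Q_z$. So $q_n\le L^d(pq_{n-1}+\alpha_k)$. Since $L^dp\le p^{1/2}\le1/2$, this gives $q_n\le p^{n/2}+2L^d\alpha_k$. Take $n=\lceil15^{-d}\kappa L\rceil$ and sum over the classes.
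\end{proof}

\section{Estimates on the contrast}\label{S:contrast}

From now on we assume that $\alpha(r)\to0$.

\begin{definition}
A \emph{scheme} at level $k$ assigns to each cube $Q$ of level $k$ a probability measure $m_Q$ on $Q$. The assignment is a measurable function of the conductances in $7Q$, and commutes with translations by $3^k\Z^d$ and with the symmetries of $\Z^d$. Write $f_z=m_{Q_z}[f]$ and $\sE_z(f)=\sE_{5Q_z}(f)$. Given positive numbers $U,V,N$, we call $z$ (or $Q_z$) \emph{good} if for all $f$
\begin{align}
\capa(Q_z)&\le U,\label{G1}\\
V(f_y-f_z)^2&\le\sE_z(f)\quad\text{for all }y\sim z,\label{G2}\\
\pi_z[(f-f_z)^2]&\le N\sE_z(f),\label{G3}
\end{align}
and \emph{bad} otherwise. For $\Theta,N\ge1$, the scheme has \emph{type} $(\Theta,N,p)$ if there is $V>0$ such that, with $U=\Theta V$, we have $\bP(0\text{ is bad})\le p$.
\end{definition}

The number $\Theta$ is the contrast. The event that $z$ is good belongs to $\sF(9Q_z)$. The aim of this section is the following result.

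\begin{proposition}\label{P:contrast}
There is $Z_0=Z_0(d)$ such that for all large $k$ there is a scheme at level $k$ of type $(Z_0,Z_0,p_k)$, where $p_k=C(\alpha_{\lfloor k/3\rfloor}+k^{-2})$.
\end{proposition}

The proof needs several lemmas. In them a scheme of type $(\Theta,N,p)$ at level $k$ is given. Multiplying all conductances by a constant, we take $V=1$ and $U=\Theta$. The letters $y,z$ denote indices of cubes of level $k$, and $z\in A$ means $3^kz\in A$. A cube of level $k+n$ is called an \emph{$L$-block}, where $L=3^n$. It contains $L^d$ indices.

For good $z$, \eqref{G1} and \eqref{G3} give
\begin{equation}\label{e:CS}
\pi_z[f^2]\le2\Theta f_z^2+2N\sE_z(f).
\end{equation}
Also, if $\wh Q$ is an $L$-block, $L\ge1$, and all $z\in5\wh Q$ are good, then
\begin{equation}\label{e:cap}
cVL^{d-2}\le\capa(\wh Q)\le CUL^{d-2}.
\end{equation}
For the lower bound apply \eqref{G2} to $u_{\wh Q}$ along $L^{d-1}$ parallel lines, on each of which the local averages fall from $1$ to $0$ in at most $L+1$ steps. For the upper bound apply \eqref{e:interp} to a cutoff $Ig$ with $g^\sharp\le C/L$ if $L\ge27$, and use $\max_{z\in\wh Q}u_z$ otherwise.

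The first lemma removes rare defects at the price of a constant factor in $\Theta$. It also damps $N$.

\begin{lemma}\label{L:boost}
Let $L=3^n\ge C$. There is a scheme at level $k+n$ with the following properties.\\
(a) If $7\wh Q$ contains at most $\kappa L$ bad indices, then the $L$-block $\wh Q$ is good for the new scheme, with parameters
\[
\wh U=C\Theta L^{d-2},\qquad\wh V=cL^{d-2},\qquad\wh N=C(\Theta+N/L^2).
\]
If it contains none, then the measures of $\wh Q$ and of its neighbours are the uniform averages of the $m_{Q_z}$ over these blocks.\\
(b) If $p\le L^{-2d}$, the new scheme has type $\big(C\Theta,\ C(\Theta+N/L^2),\ p^{cL}+CL^d\alpha_k\big)$.
\end{lemma}

\begin{proof}
Let $G(\wh Q)$ be the set of $z\in\wh Q$ such that no bad $y\in5\wh Q$ has $y_i=z_i$ for some $i$. Let $m_{\wh Q}$ be the average of $m_{Q_z}$ over $G(\wh Q)$, or over $\wh Q$ if $G(\wh Q)$ is empty. This defines a scheme. Part (b) follows from (a) and Lemma \ref{L:count}.

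To prove (a), let $\wh Q$ be centred at $0$ and write $\wh f=m_{\wh Q}[f]$. The set $G=G(\wh Q)$ has at least $L^d/2$ points, and so does the corresponding set $G'$ of any neighbouring block. Let $H$ be the set of $z\in3\wh Q$ such that, for some $i$, the hyperplane $\{y:y_i=z_i\}$ contains no bad index of $3\wh Q$. Then $G\cup G'\subset H$.

Join $z\in H$ to $y\in G$ by changing the coordinates one at a time, the $i$th one last. All indices on this path are good: before the last segment it lies in the hyperplane of $z$, and the last segment lies in a hyperplane through $y$. Each path has length at most $CL$, and each edge lies on at most $CL^{d+1}$ paths. So \eqref{G2} gives
\begin{equation}\label{e:poinc}
\sum_{z\in H}(f_z-\wh f)^2\le\frac1{|G|}\sum_{z\in H}\sum_{y\in G}(f_z-f_y)^2\le CL^2\sE_{5\wh Q}(f).
\end{equation}
Averaging over $z\in G'$ proves \eqref{G2} with $\wh V$.

Call an integer $j$ clear if no bad $y\in3\wh Q$ has a coordinate with $||y_i|-j|\le3$. At most $7d\kappa L$ integers are not clear. So there is a non-increasing function $\gamma$, equal to $1$ for $j\le0.6L$ and to $0$ for $j\ge0.9L$, such that $\gamma(j)-\gamma(j+1)$ is at most $C/L$ and vanishes unless $j$ is clear. Put $g(z)=\gamma(|z|)$. Then $Ig$ is a cutoff for $\wh Q$, we have $g^\sharp\le C/L$, and $g^\sharp$ vanishes outside $H$. By \eqref{e:interp}, $\sE(Ig)\le C\Theta L^{d-2}$, which is \eqref{G1}. By \eqref{e:interp}, \eqref{e:CS} and \eqref{e:poinc},
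\[
\pi_{Ig}[(f-\wh f)^2]\le\frac C{L^2}\sum_{z\in H}\big(\Theta(f_z-\wh f)^2+N\sE_z(f)\big)\le C(\Theta+N/L^2)\sE_{5\wh Q}(f).
\]
Lemma \ref{L:cacc}(a) turns this into \eqref{G3}.
\end{proof}

We next construct nearly affine functions. For an $\ell$-block $B$ put $\langle f,g\rangle_B=\ell^{-d}\sE_B(f,g)$, with seminorm $\|f\|_B$. Define $D_B(f)\in\R^d$ by
\[
D^i_B(f)=\ell^{-d}\sum(f_{z+\ee_i}-f_z),
\]
where the sum is over the pairs $z,z+\ee_i$ which are both good and satisfy $9Q_z\cup9Q_{z+\ee_i}\subset B$. By \eqref{G2}, $|D_B(f)|\le C\|f\|_B$. So there is $w_B:B\to\R^d$, unique up to an additive constant, with
\begin{equation}\label{e:riesz}
\langle w^i_B,f\rangle_B=D^i_B(f)\quad\text{for all }f .
\end{equation}
Let $A_B$ be the matrix with entries $\langle w_B^i,w_B^j\rangle_B=D^j_B(w^i_B)$, and let $a_B=\|w_B\|_B^2$ be its trace. Then
\[
a_B\le C,\qquad|D_B(f)|^2\le a_B\|f\|_B^2 .
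\]
These bounds do not involve $\Theta$ or $N$. By symmetry $\bE A_B=\beta_\ell\,\mathrm{Id}$, where $0\le\beta_\ell\le C$. The matrix $A_B$ is bounded and $\sF(B)$-measurable, so its entries for two blocks which do not touch have covariance at most $C\alpha_k$. Hence, for any $n$ distinct $\ell$-blocks and deterministic weights $t_B\in[0,1]$,
\begin{equation}\label{e:lln}
\bE\Big|\frac1n\sum_Bt_B(A_B-\beta_\ell\,\mathrm{Id})\Big|^2\le C(n^{-1}+\alpha_k).
\end{equation}

Let $Y$ and $Y'=Y+3^ks\,\ee_i$ be adjacent $s$-blocks with $s\ge\ell$, all of whose indices are good. Write $f_Y$ for the average of $f_z$ over $z\in Y$. Telescoping gives
\[
\frac{f_{Y'}-f_Y}s=s^{-d}\sum_{z\in Y\cup Y'}t(z)(f_{z+\ee_i}-f_z),\qquad t(z)=\frac1s\#\{0\le j<s:z-j\ee_i\in Y\}.
\]
The function $t$ varies by at most $\ell/s$ on an $\ell$-block $B$. Let $t_B$ be its mean there. Only a fraction $C/\ell$ of the pairs $z,z+\ee_i$ is not counted in any $D^i_B$. So by \eqref{G2} and Cauchy--Schwarz,
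\begin{equation}\label{e:tent}
\Big|\frac{f_{Y'}-f_Y}s-\frac{\ell^d}{s^d}\sum_{B\subset Y\cup Y'}t_BD^i_B(f)\Big|^2
\le C\Big(\frac{\ell^2}{s^2}+\frac1\ell\Big)s^{-d}\sum_{z\in Y\cup Y'}\sE_z(f).
\end{equation}
Note that $(\ell/s)^d\sum t_B=1$.

Let $\delta>0$ be small, and let $K$ be the least power of $9$ with $K\ge\delta^{-8}$. Since $0\le\beta_\ell\le C$, one of the numbers $\ell=K^j$, $1\le j\le\lceil\delta^{-4}\rceil$, satisfies $\beta_\ell-\beta_{K\ell}\le C\delta^4$. Fix such an $\ell$ and put
\begin{equation}\label{e:Lbeta}
\beta=\beta_\ell,\qquad L=K\ell,\qquad\text{so that}\quad\delta^{-16}\le L\le3^{\delta^{-5}}.
\end{equation}
Let $\Lambda$ be an $L$-block and $w=w_\Lambda$. Below, $\avg_B$ is the average over the $\ell$-blocks in $\Lambda$. Let $F^i$ equal $\nabla w^i_B$ on the edges inside such a block $B$, and $0$ on the other edges of $\Lambda$. Put
\[
\Delta=L^{-d}\sum_i\sum_{e\subset\Lambda}\mu_e(\nabla w^i-F^i)^2 .
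\]
Call $\Lambda$ \emph{flat} if all $z\in\Lambda$ are good and, for a suitable choice of the additive constant in $w$,
\begin{equation}\label{e:flat}
\Delta\le\delta^3,\qquad a_\Lambda\vee\avg_Ba_B\le d\beta+2\delta,\qquad\sum_{z\in(1-\delta)\Lambda}|w_z-\beta z|^2\le\delta^3L^{d+2}.
\end{equation}

\begin{lemma}\label{L:flat}
If $\delta\le c$, then $\bP(\Lambda\text{ is not flat})\le C\delta+3^{d\delta^{-5}}(p+\alpha_k)$.
\end{lemma}

\begin{proof}
Counting omitted pairs as above, we have $|D_\Lambda(f)-\avg_BD_B(f)|\le C\ell^{-1/2}\|f\|_\Lambda$, and $\ell^{-1/2}\le\delta^4$. By \eqref{e:riesz},
\begin{equation}\label{e:Delta}
0\le\Delta=a_\Lambda-2\avg_B\sum_iD^i_B(w^i)+\avg_Ba_B\le\avg_Ba_B-a_\Lambda+C\delta^4 .
\end{equation}
So $\bE\Delta\le C\delta^4$. Together with \eqref{e:lln} and \eqref{e:Delta}, this shows that the first two conditions in \eqref{e:flat} fail with probability at most $C\delta+C\delta^{-2}\alpha_k$.

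Suppose that all $z\in\Lambda$ are good, which fails with probability at most $L^dp$. Let $s=K^{1/2}\ell$, so that $\ell/s=s/L\le\delta^4$. Let $\Lambda'\supset(1-\delta)\Lambda$ be the union of the $s$-blocks in $\Lambda$ which do not touch its boundary. Put $\zeta_z=w_z-\beta z$. Apply \eqref{e:tent} to $w^j$, and write $D_B^i(w^j)=A_B^{ij}+D^i_B(w^j-w^j_B)$. Since $\avg_B\|w-w_B\|_B^2\le\Delta$ and $\|w\|_\Lambda\le C$, the average over adjacent $s$-blocks in $\Lambda'$ satisfies
\[
\avg_{Y\sim Y'}\ s^{-2}|\zeta_{Y'}-\zeta_Y|^2\le C(\Xi+\Delta+\delta^8).
\]
Here $\Xi$ is the average over these pairs of $|(\ell/s)^d\sum t_B(A_B-\beta\,\mathrm{Id})|^2$. By \eqref{e:lln}, $\bE\Xi\le C(\delta^8+\alpha_k)$.

Choose the constant in $w$ so that $\zeta$ has mean zero on $\Lambda'$. Apply the Poincar\'e inequality on the lattice of $s$-blocks, and then, using \eqref{G2}, within each $s$-block. This gives
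\[
L^{-d}\sum_{z\in\Lambda'}|\zeta_z|^2\le CL^2(\Xi+\Delta+\delta^8)+Cs^2\le CL^2(\Xi+\Delta+\delta^8).
\]
By Markov's inequality the right side exceeds $\delta^3L^2$ with probability at most $C\delta+C\delta^{-3}\alpha_k$.
\end{proof}

The next lemma is the dichotomy described in the introduction.

\begin{lemma}\label{L:gain}
If $\delta\le c$, then for some $n\le\delta^{-5}$ there is a scheme at level $k+n$ of type
\[
\big(C(1+\delta\Theta+\delta N),\ C(\Theta+N),\ C\delta+3^{d\delta^{-5}}(p+\alpha_k)\big).
\]
\end{lemma}

\begin{proof}
With $L$ as in \eqref{e:Lbeta} let $s=3^n=L/9$, and take the scheme of Lemma \ref{L:boost} with $s$ in place of $L$. Let $\wh Q$ be the $s$-block centred at $0$, and suppose that $\Lambda=9\wh Q$ is flat. By Lemma \ref{L:flat} it is enough to show that $\wh Q$ is good for suitable parameters.

Lemma \ref{L:boost}(a) gives \eqref{G3} with $\wh N=C(\Theta+N)$. Apply \eqref{e:tent} to $\wh Q$ and a neighbour, and use $|D_B(f)|^2\le a_B\|f\|^2_B$, Cauchy--Schwarz and \eqref{e:flat}. This gives \eqref{G2} with
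\[
\wh V=cs^{d-2}/(\beta+\delta).
\]
If $\beta\le\delta$ we keep the bound $\wh U=C\Theta s^{d-2}$ of Lemma \ref{L:boost}, and then $\wh U/\wh V\le C\delta\Theta$.

Suppose that $\beta>\delta$, and put $v=w/\beta$. By \eqref{e:flat},
\begin{equation}\label{e:v}
\sE_\Lambda(v)\le Cs^d/\beta,\qquad\sum_{z\in3\wh Q}|v_z-z|^2\le C\delta s^{d+2}.
\end{equation}
For $j=1,2,3$ let $\gamma_j:\R^d\to[0,1]$ have Lipschitz constant $20/s$, with $\gamma_j(\xi)=1$ for $|\xi|\le(8+3j)s/20$ and $\gamma_j(\xi)=0$ for $|\xi|\ge(9+3j)s/20$. Both $I\gamma_1$ and $I\gamma_3$ are cutoffs for $\wh Q$, hence so is
\[
\phi=(1-\gamma_2(v))\,I\gamma_1+\gamma_2(v)\,I\gamma_3 .
\]
If $\gamma_1^\sharp(z)\ne0$ then $\gamma_2(z)=1$, so $1-\gamma_2(v)\le C|v-z|/s$ everywhere. If $\gamma_3^\sharp(z)\neq0$ then $\gamma_2(z)=0$, so $\gamma_2(v)\le C|v-z|/s$ everywhere. By \eqref{e:prod}, \eqref{e:interp}, \eqref{e:CS} and \eqref{e:v},
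\begin{align*}
\sE(\phi)&\le Cs^{-2}\sE_\Lambda(v)+Cs^{-4}\sum_{z\in3\wh Q}\big(\Theta|v_z-z|^2+N\sE_z(v)\big)\\
&\le Cs^{d-2}\Big(\frac1\beta+\delta\Theta+\frac N{\beta s^2}\Big).
\end{align*}
Take the last expression as $\wh U$. Since $\delta<\beta\le C$ and $s^{-2}\le\delta$, we obtain $\wh U/\wh V\le C(1+\delta\Theta+\delta N)$.
\end{proof}

Lemma \ref{L:gain} improves the contrast but spoils the probability, and Lemma \ref{L:boost} does the opposite. Together they improve both. Write $\mathsf S(k,Z,t)$ for the statement that there is a scheme at level $k$ of type $(Z,Z,e^{-t})$.

\begin{lemma}\label{L:cycle}
There are $t_0$ and $C_*\ge1$, depending only on $d$, with the following property. If $t\ge t_0$, $\alpha_k\le e^{-4dt}$ and $\mathsf S(k,Z,t)$ holds, then $\mathsf S(k+n,C_*+Z/2,2t)$ holds for every integer $n\in[t/2,t]$.
\end{lemma}

\begin{proof}
Lemma \ref{L:gain} with $\delta=t^{-1/6}$ uses at most $t^{5/6}$ levels and gives type $(C(1+\delta Z),CZ,C\delta)$. We now apply Lemma \ref{L:boost}(b) three times.

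First let $L$ be the largest power of $3$ with $C\delta\le L^{-2d}$. Then $L\ge ct^{1/(12d)}$, and we get type $(Z',Z',\exp(-t^c))$ with $Z'=C(1+t^{-c}Z)$.

Next take $L\in[t^2,3t^2]$. The probability of a bad cube becomes at most $e^{-ct^2}+Ct^{2d}e^{-4dt}\le e^{-3dt}$.

Finally take $L=3^{n'}$, where $n'\in[t/4,t]$ brings the total number of levels to $n$. This is allowed because $e^{-3dt}\le3^{-2dt}$. The probability becomes at most $e^{-cLt}+C3^{dt}e^{-4dt}\le e^{-2t}$.

The last two steps multiply $Z'$ by a constant, and $C(1+t^{-c}Z)\le C_*+Z/2$ for large $t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:contrast}]
We may take $t_0$ large. Choose $k_0$ with $\alpha_{k_0}\le e^{-4dt_0}$, and let $m_Q$ be the uniform measure on cubes of level $k_0$. The conductances are positive and finite, so for each $\om$ the inequalities \eqref{G1}--\eqref{G3} hold with some $U,V,N$. Hence $\mathsf S(k_0,Z,t_0)$ holds for some finite $Z$. Every large integer is a sum of many integers from $[t_0/2,t_0]$. So repeated use of Lemma \ref{L:cycle} with $t=t_0$ gives $\mathsf S(k,3C_*,t_0)$ for all large $k$.

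Now fix a large $k$, and define $T$ by $e^{-4dT}=\alpha_{\lfloor k/2\rfloor}+1/k$. Then $t_0\le T\le\log k$. Starting at level $\lfloor k/2\rfloor$, apply Lemma \ref{L:cycle} with $t=t_0,2t_0,4t_0,\dots$ as long as $t\le T$. This takes at most $2T$ levels. Then apply it repeatedly with $t=T$, choosing the steps so as to end at level $k$. We obtain $\mathsf S(k,3C_*,T)$.

Finally apply Lemma \ref{L:boost}(b) with a fixed $L=3^n$ such that $cL\ge8d$. At level $k+n$ this gives type $(Z_0,Z_0,(\alpha_{\lfloor k/2\rfloor}+1/k)^2+C\alpha_k)$, which implies the proposition.
\end{proof}

From now on each large level $k$ carries the scheme of Proposition \ref{P:contrast}. Note that $p_k\to0$, and that $\sum p_k<\infty$ under \eqref{e:dini}.

\section{Estimates on harmonic functions}

We first pass from energy bounds to pointwise bounds. For a cube $Q$ let $M(Q)$ be the least constant such that
\[
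\max_Qh\le\frac{\pi_Q[h]}{\capa(Q)}+M(Q)\Big(\frac{\sE_{5Q}(h)}{\capa(Q)}\Big)^{1/2}
\]
for all $h$ with $\sL h\ge0$ in $4Q$. It is finite and $\sF(5Q)$-measurable. If $h$ is harmonic in $4Q$, then applying this to $\pm h$ gives
\begin{equation}\label{e:osc}
(\osc_Qh)^2\le4M(Q)^2\,\sE_{5Q}(h)/\capa(Q).
\end{equation}
Let $q_k(t)=\bP(M(Q)>t)$ for a cube $Q$ of level $k$.

\begin{lemma}\label{L:max}
There is $M_0=M_0(d)$ such that $q_k(M_0)\to0$. Under \eqref{e:dini}, $\sum_kq_k(M_0)<\infty$.
\end{lemma}

\begin{proof}
Use the scheme at level $k$, with $V=1$ and $r=3^k$. Let $L=3^n$ be a large constant, and let $\wh Q$ be the $L$-block centred at $0$. Suppose that all $z\in7\wh Q$ are good, and that at most $\kappa L$ of them have $M(Q_z)>t$. We claim that, for a suitable $L$,
\begin{equation}\label{e:Mrec}
M(\wh Q)\le C_1+t/2,\qquad C_1=C_1(d).
\end{equation}

Let $\sL h\ge0$ in $4\wh Q$, with $\sE_{5\wh Q}(h)=1$ and $\pi_{\wh Q}[h]=0$. Lemma \ref{L:boost}(a) and \eqref{e:cap} give $|m_{\wh Q}[h]|\le C$. By \eqref{e:poinc}, $|h_z|\le CL$ for $z\in3\wh Q$. For these $z$ we have $\capa(Q_z)\ge c$. So by \eqref{G3} and Chebyshev's inequality, $g=(h-CL)_+$ vanishes on at least half of the mass of $\pi_z$, if $C$ is large enough. Applying \eqref{G3} to $g$ gives $\frac12\capa(Q_z)g_z^2\le Z_0\sE_z(g)$, and therefore
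\begin{equation}\label{e:hole}
\pi_z[g^2]\le C\sE_z(g),\qquad z\in3\wh Q .
\end{equation}

Put $\mathsf F(j)=\sE_{\ball(0,jr)}(g)$. For $L\le j\le1.4L$ apply Lemma \ref{L:cacc}(b) with $\chi=I\mathbf 1_{\{|z|\le j\}}$. By \eqref{e:interp} and \eqref{e:hole},
\[
\mathsf F(j-5)\le C\big(\mathsf F(j+5)-\mathsf F(j-5)\big).
\]
Thus $\mathsf F(j-5)\le\frac C{C+1}\mathsf F(j+5)$, and iteration gives $\mathsf F(L)\le e^{-cL}$.

There is $j\in[0.6L,0.9L]$ such that $M(Q_z)\le t$ whenever $|z|=j$. On these cubes $g\le C(1+t)e^{-cL}$, by \eqref{e:hole} and the definition of $M(Q_z)$. By the maximum principle the same bound holds on $\wh Q$. Since $\capa(\wh Q)\le CL^{d-2}$, we get $M(\wh Q)\le CL^{d/2}(1+(1+t)e^{-cL})$. This proves \eqref{e:Mrec}.

Take $L$ so large that also $cL\ge2$ in Lemma \ref{L:count}. Then, whenever $q_k(t)\le L^{-2d}$,
\[
q_{k+n}(C_1+t/2)\le\tfrac12q_k(t)+C(p_k+\alpha_k).
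\]
Choose $k_1$ so that the last term is at most $L^{-2d}/2$ for $k\ge k_1$. Then choose $t$ so that $q_k(t)\le L^{-2d}$ for $k_1\le k<k_1+n$. Iterating, we get $q_k(3C_1)\le L^{-2d}$ for all large $k$. The same inequality with $t=3C_1$ now proves the lemma, with $M_0=3C_1$.
\end{proof}

Let $O_R=\{x\in\Z^d:\|x\|_2<R\}$, and let $\tau_R$ be the exit time from $O_R$.

\begin{proposition}\label{P:exit}
For every harmonic polynomial $\varphi$ on $\R^d$, as $R\to\infty$,
\[
\max_{x\in O_{R/2}}\big|E^x_\om\varphi(X_{\tau_R}/R)-\varphi(x/R)\big|\to0\quad\text{in $\bP$-probability.}
\]
\end{proposition}

\begin{proof}
In this proof constants may depend on $\varphi$. Fix a small $\delta$ and put $S_0=3^{\delta^{-5}}/\delta$. For large $R$ choose $k$ so that $S=3^{-k}R\in[S_0,3S_0)$. Use the scheme at level $k$ with $V=1$, and take $\ell,L,\beta$ from \eqref{e:Lbeta}. Thus $L\le\delta S$.

Let $\iota$ be the result of applying $I$ to the map $z\mapsto z$. Then $|\iota-z|\le3$ on $3Q_z$. If all indices in $3B$ are good, where $B$ is an $\ell$-block, then $\|\iota\|_B\le C$ and $D^1_B(\iota^1)\ge1/2$, so $a_B\ge c$. Hence $\beta\ge c$ for large $R$.

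Since $S\le3S_0$, Proposition \ref{P:contrast} and Lemmas \ref{L:flat} and \ref{L:max} show that for large $R$ the following hold with probability at least $1-C\delta^{1/2}$:
\begin{itemize}
\item all $z$ with $|z|\le3S$ are good;
\item $M(Q)\le M_0$ for all cubes $Q\subset\ball(0,R)$ of level at least $k$;
\item at most $\delta^{1/2}(S/L)^d$ of the $L$-blocks meeting $O_R$ are not flat.
\end{itemize}
We work on this event.

\emph{Step 1: local corrections.} Let $\Lambda\subset O_R$ be flat and $v=w_\Lambda/\beta$. Let $\chi=I\gamma$, where $0\le\gamma\le1$, $\gamma=1$ on $(1-4\delta)\Lambda$, $\gamma=0$ outside $(1-2\delta)\Lambda$, and $\gamma^\sharp\le C/(\delta L)$. Put $\psi_\Lambda=\chi(v-\iota)$ and $A=\Lambda\setminus(1-5\delta)\Lambda$. By \eqref{e:prod},
\[
\sE_\Lambda(\iota+\psi_\Lambda-v)\le2\sE_A(\iota-v)+2\pi_\chi[\|v-\iota\|_2^2].
\]
We have $\sE_A(\iota)\le C\delta L^d$. The $\ell$-blocks meeting $A$ form a fraction at most $C\delta$ of those in $\Lambda$, and $a_B\le C$, so $\sE_A(v)\le C(\Delta+\delta)L^d\le C\delta L^d$. By \eqref{e:interp}, \eqref{e:CS} and \eqref{e:flat},
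\[
\pi_\chi[\|v-\iota\|_2^2]\le\frac C{\delta^2L^2}\sum_{z\in(1-\delta)\Lambda}\big(|v_z-z|^2+1+\sE_z(v)\big)\le C\delta L^d .
\]
So $\|\iota+\psi_\Lambda-v\|_\Lambda^2\le C\delta$. In particular $\|\psi_\Lambda\|_\Lambda\le C$, and by \eqref{e:riesz}, for all $f$,
\begin{equation}\label{e:local}
\langle\iota^i+\psi^i_\Lambda,f\rangle_\Lambda=\beta^{-1}D^i_\Lambda(f)+O(\delta^{1/2})\|f\|_\Lambda .
\end{equation}

\emph{Step 2: an energy estimate.} Let $\varphi_S(z)=\varphi(z/S)$, and let $b_\Lambda$ be the gradient of $\varphi_S$ at the central index of $\Lambda$. Put
\[
g=I\varphi_S+\sum b_\Lambda\cdot\psi_\Lambda,
\]
summing over the flat $L$-blocks contained in $O_R$. Let $h$ be harmonic in $O_R$ and equal to $g=I\varphi_S$ outside $O_R$. Then $f=g-h$ satisfies $\sE(f)=\sE(g,f)$.

For every $L$-block meeting $O_R$ we have $|b_\Lambda|\le C/S$ and $\|I\varphi_S-b_\Lambda\cdot\iota\|_\Lambda\le CL/S^2\le C\delta/S$. For the blocks used in the sum, \eqref{e:local} therefore gives
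\[
\langle g,f\rangle_\Lambda=\beta^{-1}b_\Lambda\cdot D_\Lambda(f)+O(\delta^{1/2}/S)\|f\|_\Lambda .
\]
At most $C\delta^{1/2}(S/L)^d$ other blocks meet $O_R$. For them the same formula holds with error $O(1/S)\|f\|_\Lambda$. On the edges which meet $O_R$ and join different blocks, $g$ has energy at most $CS^{d-2}/L$. By Cauchy--Schwarz,
\[
\sE(g,f)=\beta^{-1}L^d\sum_\Lambda b_\Lambda\cdot D_\Lambda(f)+O(\delta^{1/4})S^{d/2-1}\sE(f)^{1/2}.
\]
As in \eqref{e:tent}, the expression $L^d\sum_\Lambda b_\Lambda\cdot D_\Lambda(f)$ differs from
\[
\sum_z\sum_i\big(\varphi_S(z+\ee_i)-\varphi_S(z)\big)(f_{z+\ee_i}-f_z)
\]
by at most $C(L/S+L^{-1/2})S^{d/2-1}\sE(f)^{1/2}$. Since $\varphi$ is harmonic, the lattice Laplacian of $\varphi_S$ is $O(S^{-3})$ for $|z|\le2S$. By \eqref{G2} and the Poincar\'e inequality, $\sum_zf_z^2\le CS^2\sE(f)$. Summation by parts thus bounds the last double sum by $CS^{d/2-2}\sE(f)^{1/2}$. We conclude that
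\begin{equation}\label{e:small}
\sE(g-h)\le C\delta^{1/2}S^{d-2}.
\end{equation}

\emph{Step 3: a pointwise estimate.} The Poincar\'e inequality also gives $\sum_z|(\psi_\Lambda)_z|^2\le CL^{d+2}$ for each $\Lambda$. With \eqref{e:small} and $L\le\delta S$ this yields
\begin{equation}\label{e:L2}
\sum_{|z|\le S}(h_z-\varphi_S(z))^2\le C\delta^{1/2}S^d .
\end{equation}
Let $x\in O_{R/2}$, and let $Q$ be the cube containing $x$ with side $\theta R$, where $\delta^{1/(4d)}\le\theta<3\delta^{1/(4d)}$. Then $5Q\subset O_R$ is a union of $L$-blocks, so $\sE_{5Q}(g)\le C\theta^dS^{d-2}$. By \eqref{e:small} the same bound holds for $h$. By \eqref{e:cap}, $\capa(Q)\ge c(\theta S)^{d-2}$. Hence \eqref{e:osc} gives $\osc_Qh\le C\theta$.

By \eqref{e:L2}, some $z\in Q$ has $|h_z-\varphi_S(z)|\le C\delta^{1/8}\le C\theta$. So $|h(x)-\varphi(x/R)|\le C\theta$. Finally $h(x)=E^x_\om I\varphi_S(X_{\tau_R})$ differs from $E^x_\om\varphi(X_{\tau_R}/R)$ by at most $C/S$. Since $\delta$ is arbitrary, the proof is complete.
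\end{proof}

\begin{proof}[Proof of Theorem \ref{T:weak}]
Harmonic polynomials are dense in the continuous functions on the unit sphere. So by Proposition \ref{P:exit} the Prokhorov distance between the law of $X_{\tau_R}/R$ under $P^x_\om$ and the Brownian exit law of the unit ball from $x/R$ tends to $0$ in probability, uniformly in $x\in O_{R/2}$. By stationarity the same holds for balls with any deterministic lattice centre.

Fix $\theta>0$. Let $\xi'_0=0,\xi_1',\dots$ be the successive points at which $W$ has moved Euclidean distance $\theta$ from the previous point. Choose $n$ so that $\|\xi_n'\|_2>2$ with probability at least $1-\theta$. Take a finite $\eta$-net of the Euclidean ball of radius $2n\theta$, with $\eta$ small, and round its points to $\eps\Z^d$. Define $\xi_0=0,\xi_1,\dots,\xi_n$ by running $\eps X$ from $\xi_j$ until it leaves the ball of radius $\theta$ about the net point nearest to $\xi_j$.

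Only finitely many balls are involved. Hence, with $\bP$-probability tending to $1$ as $\eps\to0$, all conditional laws of the increments $\xi_{j+1}-\xi_j$ are close to the uniform law on the sphere of radius $\theta$, with an error that tends to $0$ with $\eta$. For small $\eta$ we can then couple $X$ and $W$ so that $|\xi_j-\xi_j'|\le\theta$ for all $j\le n$, with probability at least $1-\theta$. On this event the two curves, run up to the $n$th point, are within distance $C\theta$.

The piece of $W$ between its first visits to the spheres of radii $1-C\theta$ and $1+C\theta$ has diameter tending to $0$ in probability as $\theta\to0$. So $\Gamma^\eps$ and $\Gamma$ are also close, with high probability. Letting $\theta\to0$ proves the theorem.
\end{proof}

\section{The quenched invariance principle}

In this section we assume \eqref{e:dini}, and constants may depend on the law of the environment. Let $V_k$ be the parameter $V$ of the scheme at level $k$, and put $\sigma_k=3^{-k(d-2)}V_k$. By \eqref{e:cap}, a cube of level $k$ has with positive probability a capacity comparable to both $V_k$ and $V_{k-1}$. So $V_k\asymp V_{k-1}$ for large $k$. We shall show that $\sigma_k$ stays bounded above and below, and deduce that there is a corrector which is sublinear everywhere.

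To make the construction stationary we shift the grids at random, as in \cite{BBT1}. Translate the cubes of level $k$, with their scheme, by $\mathcal O_k$. Here $\mathcal O_k$ is uniform modulo $3^k$, we have $\mathcal O_{k+1}\equiv\mathcal O_k$ modulo $3^k$, and the sequence is independent of $\mu$. The enlarged system is ergodic, being the product of a mixing system and an ergodic one.

Call a cube $Q$ of level $k$ \emph{regular} if $M(Q)\le M_0$ and all cubes of levels $k$ and $k-1$ in $9Q$ are good. Then $\capa(Q)\asymp V_k$. By Proposition \ref{P:contrast}, Lemma \ref{L:max} and the Borel--Cantelli lemma, a.s.\ for every $A>0$,
\begin{equation}\label{e:BC}
\text{all cubes of level $k$ meeting $\ball(0,A3^k)$ are regular, for all large $k$.}
\end{equation}

\begin{lemma}\label{L:levels}
Let $Q$ be a regular cube of a large level $k$. Let $Q'$ be a cube of level $k$ or $k-1$, disjoint from $Q$ and joined to it by an edge. Then $V_k(m_Q[f]-m_{Q'}[f])^2\le C\sE_{9Q}(f)$.
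\end{lemma}

\begin{proof}
For level $k$ this is \eqref{G2}. Otherwise $Q'$ is a neighbour of a cube $Q''\subset Q$ of level $k-1$, and by \eqref{G2} it is enough to prove the bound for $Q''$. Let $g=u_Q(f-m_Q[f])$. By \eqref{e:prod} and \eqref{G3}, $\sE(g)\le C\sE_{5Q}(f)$. We have $m_{Q''}[g]=m_{Q''}[f]-m_Q[f]$. Now apply \eqref{G2} to $g$ along a chain of boundedly many cubes of level $k-1$, from $Q''$ to a cube on which $g=0$.
\end{proof}

We next make a Whitney decomposition. Fix a large $k_0$, write $k(Q)$ for the level of $Q$, and put
\[
\rho(x)=3^{k_0}\vee\sup\big\{3^{k(Q)}-\dist(x,Q)/100:\ k(Q)\ge k_0,\ Q\text{ is not regular}\big\}.
\]
By \eqref{e:BC}, a.s.\ $\rho$ is finite and $\max_{\ball(0,R)}\rho=o(R)$. Also $\rho$ has Lipschitz constant $1/100$.

Let $Q(x)$ be the smallest cube containing $x$ whose side exceeds $\rho(x)$. It is regular, by the definition of $\rho$. If $x'\in9Q(x)$ then $|\rho(x')-\rho(x)|\le0.15\rho(x)$, so the levels of $Q(x)$ and $Q(x')$ differ by at most $1$. It follows that the maximal cubes among the $Q(x)$ form a partition $\mathcal W$ of $\Z^d$, that adjacent cubes of $\mathcal W$ differ in level by at most $1$, and that the sets $9Q$, $Q\in\mathcal W$, have bounded overlap.

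Let $k(x)$ be the level of the cube $Q\in\mathcal W$ containing $x$, and for this cube put $\wt f(x)=m_Q[f]$. For a Lipschitz function $g$ put
\[
Jg=\frac{\sum_{Q\in\mathcal W}g(x_Q)u_Q}{\sum_{Q\in\mathcal W}u_Q},
\]
where $x_Q$ is the centre of $Q$. Suppose that $\rho\le cR$ on $\ball(0,2R)$. The argument for \eqref{e:interp}, with $3^{2k(Q)}\capa(Q)\le C\sigma_{k(Q)}|Q|$, gives
\begin{equation}\label{e:W1}
\sE_{\ball(0,R)}(Jg)\le C\operatorname{Lip}(g)^2\sum_{x\in\ball(0,2R)}\sigma_{k(x)} .
\end{equation}
At most $C3^{k(d-1)}$ edges leave a cube $Q\in\mathcal W$ of level $k$. By Lemma \ref{L:levels}, the sum of $|\nabla\wt f|$ over those leading to cubes no larger than $Q$ is at most $C(|Q|/\sigma_k)^{1/2}\sE_{9Q}(f)^{1/2}$. Hence
\begin{equation}\label{e:W2}
\sum_{e\subset\ball(0,R)}|\nabla\wt f|\le C\Big(\sum_{x\in\ball(0,2R)}\sigma_{k(x)}^{-1}\Big)^{1/2}\sE_{\ball(0,2R)}(f)^{1/2}.
\end{equation}

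\begin{lemma}\label{L:sigma}
We have $c\le\sigma_k\le C$ for all $k\ge k_0$.
\end{lemma}

\begin{proof}
Let $\nu_j=\bP(k(0)=j)$, so that $\sum\nu_j=1$. Let $Q$ be the cube of level $k$ containing $0$, and $R=3^{k+1}$. With probability tending to $1$, $Q$ is regular and $\rho\le c3^k$ on $\ball(0,2R)$, where $c$ is as small as we like. In particular $k(x)<k$ there. By stationarity and Markov's inequality, for large $k$ there is an environment in which these properties hold and, for both signs,
\[
\sum_{x\in\ball(0,2R)}\sigma_{k(x)}^{\pm1}\le C3^{kd}\sum_{j<k}\nu_j\sigma_j^{\pm1}.
\]
Let $g$ take values in $[0,1]$, equal $1$ on $\frac43Q$ and $0$ outside $\frac53Q$, and have $\operatorname{Lip}(g)\le C3^{-k}$. Then $Jg$ is a cutoff for $Q$, so \eqref{e:W1} bounds $\capa(Q)$ from above. If $f=u_Q$, then $\wt f=1$ on $Q$ and $\wt f=0$ outside $3Q$. So the left side of \eqref{e:W2} is at least $3^{k(d-1)}$, and \eqref{e:W2} bounds $\capa(Q)$ from below. Since $\capa(Q)\asymp3^{k(d-2)}\sigma_k$, these two bounds read
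\[
\sigma_k^{\pm1}\le C\sum_{j<k}\nu_j\sigma_j^{\pm1}.
\]
The sums on the right grow by a factor at most $1+C\nu_k$ at step $k$, so they are bounded.
\end{proof}

\begin{lemma}\label{L:corr}
There is a random map $\Phi:\Z^d\to\R^d$ with stationary gradient such that $\Phi(0)=0$, $\bE\pi_\Phi(0)<\infty$, and a.s.\ $\sL\Phi=0$ and $\Phi(x)=x+o(|x|)$ as $|x|\to\infty$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the Hilbert space of random functions modulo constants, with stationary gradient and norm $(\bE\pi_f(0))^{1/2}$. Let $v$ be the result of applying $J$ to the identity map. Then $v(x)-x$ is stationary, and $|v(x)-x|\le C\rho(x)$. By \eqref{e:W1} and Lemma \ref{L:sigma}, a.s.\ $\sE_{\ball(0,R)}(v)\le CR^d$ for large $R$. By the ergodic theorem the components of $v$ lie in $\mathcal H$.

Let $\mathcal H_0$ be the closure of the set of bounded stationary functions in $\mathcal H$. Obtain $\Phi$ by subtracting from each component of $v$ its projection on $\mathcal H_0$. Any bounded stationary function supported on the sites with $\sum_{x'}\mu_{xx'}\le n$ belongs to $\mathcal H_0$. Testing against these gives $\sL\Phi=0$.

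For any $\eta>0$ we can write $\Phi=v+\psi+g$, with $\psi$ bounded and $\bE\pi_g(0)\le\eta^2$. We have $\wt v(x)-x=o(R)$ uniformly on $\ball(0,R)$, and $\wt\psi$ is bounded. By the $\ell^1$ Poincar\'e inequality, \eqref{e:W2}, Lemma \ref{L:sigma} and the ergodic theorem,
\[
\limsup_{R\to\infty}R^{-d-1}\min_b\sum_{x\in\ball(0,R)}|\wt g(x)-b|\le C\eta .
\]
Since $\eta$ is arbitrary, a.s.\ there are $b_R\in\R^d$ with
\begin{equation}\label{e:L1}
\sum_{x\in\ball(0,R)}|\wt\Phi(x)-x-b_R|=o(R^{d+1}).
\end{equation}

Fix a small $\theta>0$, and consider the cubes $Q$ meeting $\ball(0,R/2)$ with side in $[\theta R,3\theta R)$. For large $R$ they are regular by \eqref{e:BC}, and they are unions of cubes of $\mathcal W$. The ergodic theorem, applied to the dilates by $R$ of finitely many boxes, gives $\sE_{5Q}(\Phi)\le C(\theta R)^d$ for all of them. By \eqref{e:osc} and Lemma \ref{L:sigma}, $\osc_Q\Phi\le C\theta R$. On $Q$ the values of $\wt\Phi$ are averages of values of $\Phi$ on $Q$. So \eqref{e:L1} implies
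\[
\max_{x\in\ball(0,R/2)}|\Phi(x)-x-b_R|\le C\theta R+o(R).
\]
Taking $x=0$ bounds $b_R$. Now let $\theta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:quenched}]
Let $p^\om_s(x,x')$ be the transition probabilities of $X$, killed at its explosion time if that is finite. They are symmetric and substochastic, so by stationarity
\[
\bE\sum_xp^\om_s(0,x)\pi_\Phi(x)=\bE\Big(\pi_\Phi(0)\sum_xp_s^\om(0,x)\Big)\le\bE\pi_\Phi(0).
\]
As $\Phi$ is harmonic, for a.e.\ $\om$ and all $t$ and $R$,
\[
E^0_\om\|\Phi(X_{t\wedge\tau_R})\|_2^2\le2\int_0^t\sum_xp^\om_s(0,x)\pi_\Phi(x)\,ds<\infty .
\]
Since $|\Phi(x)|\to\infty$, it follows that $P^0_\om(\tau_R\le t)\to0$ as $R\to\infty$. So $X$ does not explode, and $\Phi(X_t)$ is a square integrable martingale.

The rest is the standard argument; see \cite{BD,Bi}. The enlarged environment seen from $X$ is a stationary process, and it is ergodic because the conductances are positive. By the ergodic theorem, for a.e.\ $\om$ the predictable covariation of $\eps\Phi(X_{t/\eps^2})$ converges a.s.\ to $t\mathsf A$, where
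\[
\mathsf A=\bE\sum_{x\sim0}\mu_{0x}\Phi(x)\Phi(x)^T .
\]
For the same reason, the compensator of the sum of the squares of its jumps larger than any fixed size tends to $0$. These are the hypotheses of the martingale functional central limit theorem \cite{He}. Hence $\eps\Phi(X_{t/\eps^2})$ converges in law under $P^0_\om$ to a Brownian motion with covariance $\mathsf A$. Since $\Phi(x)=x+o(|x|)$, so does $\eps X_{t/\eps^2}$. This conclusion does not involve the random grids, so it holds for a.e.\ environment $\mu$.

For $\xi\ne0$ the function $\xi\cdot\Phi$ is not constant, so $\mathsf A$ is positive definite. The limit law inherits the symmetries of the environment, and therefore $\mathsf A=\sigma^2\,\mathrm{Id}$ with $\sigma\in(0,\infty)$.
\end{proof}

\end{document}
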